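\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{question}[theorem]{\bf Question}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bI}{{\mathbf I}}
\newcommand{\bJ}{{\mathbf J}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Pic}{\operatorname{Pic}}
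\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ddiv}{\operatorname{div}}


\title[Polystability and moduli of cscK manifolds]{Polystability and
moduli of cscK manifolds with arbitrary automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the polarized complex manifolds $(X,L)$ with a given Hilbert
polynomial. We prove that if $c_1(L)$ contains a Kaehler metric of
constant scalar curvature (cscK), then $(X,L)$ is polystable, in the
sense of Mumford, with respect to the CM line bundle. Nothing is
assumed about the automorphism group, so the Chow points of $(X,L)$
may well be unstable. We deduce that the manifolds admitting a smooth
isotrivial degeneration to a cscK manifold form a Zariski open set,
and that this set has a good moduli space whose points are the cscK
manifolds. This moduli space is a quasiprojective scheme, and the CM
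line bundle is ample on it.
\end{abstract}

\section{Introduction}

Let $(X,L)$ be a polarized manifold, that is, a connected complex
projective manifold of dimension $n\geq1$ with an ample line bundle.
We call $(X,L)$ cscK if $c_1(L)$ contains a Kaehler metric of constant
scalar curvature. As Fujiki and Donaldson observed, such metrics are
the zeroes of a moment map. In finite dimensions the theory of Kaehler
moment maps has two halves. The first decides which orbits of the
complexified group contain a zero. Mundet i Riera \cite{M} does this in
terms of maximal weights, for arbitrary stabilizers. The second, which
is the reason for asking, says that those orbits are the points of a
well behaved quotient of an open set. For the scalar curvature the
first half is now known (see Theorem \ref{thm:YTD} below). This paper
is about the second half.

Fix a polynomial $h$. By Matsusaka's big theorem there is some $k_0$
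such that $k_0L$ is very ample and has no higher cohomology for every
$(X,L)$ with Hilbert polynomial $h$. (We write tensor products of line
bundles additively.) These pairs, endowed with a basis of $H^0(X,k_0L)$
up to a scalar, are parameterized by a quasiprojective scheme $H$. The
orbits of $G_0=\PGL(h(k_0))$ in $H$ are the isomorphism classes of
pairs. Imitating the finite dimensional case, we call $x\in H$
polystable if it represents a cscK manifold, and semistable if the
closure of $G_0\cdot x$ in $H$ contains a polystable point. We obtain
subsets $H^{ps}\subset H^{ss}\subset H$.

\begin{question}
\label{question}
Is $H^{ss}$ Zariski open? Does it have an algebraic quotient whose
points are the polystable orbits? If so, is the quotient
quasiprojective?
\end{question}

A complex analytic moduli space of cscK manifolds was constructed by
Fujiki and Schumacher \cite{FS} for discrete automorphism groups, and
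by Dervan and Naumann \cite{DN} in general. On the algebraic side,
Viehweg \cite{V} constructed quasiprojective moduli spaces when $K_X$
is semiample. For Fano manifolds with $L=-K_X$ the answer to Question
\ref{question} is affirmative \cite{O,LWX} (see also \cite{CP,XZ}), by
methods which are particular to that case. For other polarizations and
finite automorphism groups, Zariski openness has been obtained under
geometric bounds on the metrics \cite{D3,ZZ}, and Dervan \cite{De}
proved that the cscK locus is a countable intersection of Zariski open
sets. See \cite{BJ4} for a recent account of the problem. Without a
stability condition, moduli spaces of polarized manifolds need not be
quasiprojective \cite{K2}.

Continuous automorphisms bring a difficulty of their own. Donaldson
\cite{D1} proved that a cscK manifold with finite automorphism group is
asymptotically Chow stable, and this suggests constructing the quotient
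from Chow points. However, Ono, Sano and Yotsutani \cite{OSY} found a
toric Kaehler--Einstein sevenfold which is asymptotically Chow
unstable: its automorphisms act nontrivially on the fiber of the Chow
line bundle, so all invariants vanish on it. The natural line bundle
without this defect is the CM line bundle $\Lambda$ (see Section
\ref{ss:CM}), on which the automorphisms act through the Futaki
invariant. But $\Lambda$ need not even be nef on the Hilbert scheme
\cite{FR}, so the Hilbert--Mumford criterion does not apply to it, and
K-stability does not by itself produce invariant sections of $\Lambda$.

In this paper we construct such sections. Our main result, proved in
Section \ref{s:proof-main}, answers Question \ref{question}.

\begin{theorem}
\label{thm:main}
For any Hilbert polynomial $h$ the following holds.
\begin{enumerate}
\item $H^{ss}$ is Zariski open in $H$, and $H^{ps}$ is constructible.
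\item There is a good quotient $q:H^{ss}\to M$. An orbit is closed in
$H^{ss}$ if and only if it is polystable. So the closed points of $M$
are the isomorphism classes of cscK manifolds with Hilbert polynomial
$h$.
\item $M$ is a quasiprojective scheme, and a multiple of $\Lambda$
descends to an ample line bundle on $M$.
\item There is a finite dimensional $G_0$-module
$R\subset H^0(H,m\Lambda)$, for some $m>0$, such that $x\in H$ is
polystable if and only if evaluation at $x$ is a nonzero vector of
$R^*$ with closed orbit.
\end{enumerate}
\end{theorem}

Here a good quotient is an affine invariant morphism satisfying
$\cO_M=(q_*\cO)^{G_0}$. Thus $M$ is a good moduli space, in the sense
of Alper, for the stack $[H^{ss}/G_0]$. We neither reduce nor normalize
$H$. By (4) and the Kempf--Ness theorem, the cscK condition becomes
polystability for a Hamiltonian action on a projective space, to which
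the criterion of \cite{M} applies (we do not obtain an explicit $R$).
Statement (2) contains the uniqueness of cscK degenerations, proved by
Chen and Sun \cite{CS} using the Calabi flow.

The core of Theorem \ref{thm:main} is the following result. For a
section $s$ of a line bundle on $H$, let $H_s$ be the open set where
$s$ does not vanish.

\begin{theorem}
\label{thm:section}
Let $x\in H^{ps}$ and let $Z\subset H$ be a Zariski closed invariant
subset not containing $x$. There is an invariant section
$s\in H^0(H,m\Lambda)$, for some $m>0$, such that $H_s$ is affine,
contains $x$, and is disjoint from $Z$.
\end{theorem}

To prove it we build a linear system in a multiple of $\Lambda$ as a
product of several others. The main factor is a discriminant of $X$
embedded by $|kL|$. As in Paul's work \cite{P}, its maximal weights are
governed by the K-energy and the Chow weight. Its line bundle differs
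from a multiple of $\Lambda$ by an error of order $1/k$, on which the
automorphisms may act nontrivially. Three further factors cancel the
error exactly, at a cost in the maximal weights which is bounded
independently of $k$. One of them comes from Viehweg's weak positivity
theorem. We apply it on an open subset of a projective bundle whose
complement has codimension two, so that the resulting sections are
polynomials of known degree. The idea of combining weak positivity with
the ampleness of the Pl\"ucker bundle is due to Viehweg \cite{V} and
Koll\'ar \cite{K1}. For Fano varieties, Codogni and Patakfalvi
\cite{CP} used uniform stability to compare direct images with the CM
line bundle.

The proofs rely on two substantial results on cscK metrics: the uniform
Yau--Tian--Donaldson correspondence, which is taken in part from the
recent preprints \cite{BJ3,T}, and the deformation theorem of
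Sz\'ekelyhidi and Br\"onnle. They are stated as Theorems \ref{thm:YTD}
and \ref{thm:deformation}.

Section \ref{s:setup} contains the notation and the facts on
K-stability which we need. In Section \ref{s:covariants} we construct
the four linear systems and estimate their maximal weights. Theorem
\ref{thm:section} is proved in Section \ref{s:proof-section} and
Theorem \ref{thm:main} in Section \ref{s:proof-main}, except for one
lemma, whose proof occupies Section \ref{s:generic}.

\section{The CM line bundle, covariants and maximal weights}
\label{s:setup}

\subsection{The CM line bundle}
\label{ss:CM}
Let $\pi:\cX\to B$ be flat and projective of relative dimension $n$.
The map $L\mapsto\det R\pi_*L$ is polynomial of degree at most $n+1$,
and its $(n+1)$-st difference is the Deligne pairing
$\la L_0,\dots,L_n\ra$ (see \cite{KM,Du}). This is a line bundle on
$B$, multilinear in the $L_i$ and compatible with base change. If $B$
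is a complete curve then its degree is $L_0\cdots L_n$. Sections $s_i$
of $L_i$ have a resultant $\la s_0,\dots,s_n\ra$, the determinant of
their Koszul complex. It is a section of $\la L_0,\dots,L_n\ra$ which
vanishes exactly under the fibers where the $s_i$ have a common zero.
For relatively very ample $L_i$ it is a homogeneous polynomial in each
$s_i$, whose degree is the intersection number on a fiber of the other
$n$ line bundles.

Let $V=L^n$ and $\bar S=-nK_X\cdot L^{n-1}/V$. For a family of
polarized manifolds with relative canonical bundle $K$, the CM line
bundle is the $\QQ$-line bundle
$$\Lambda=\frac1V\Big(\la K,L,\dots,L\ra+
\frac{\bar S}{n+1}\la L,\dots,L\ra\Big).$$
It does not change if we twist $L$ by a line bundle from the base, so
it defines a linearized $\QQ$-line bundle on $H$.

Fix a connected component of $H$. Until Section \ref{ss:nonreduced} all
parameter spaces are given their reduced structure. Let $\cM$ be the
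stack of pairs $(X,L)$ in this component, together with a generator of
$\la L,\dots,L\ra$. Then
$$\la L,\dots,L\ra=0,\qquad \la K,L,\dots,L\ra=V\Lambda
\qquad\text{in }\Pic(\cM)_{\QQ}.$$
Only finitely many scalars acting on $L$ preserve the generator. If a
stack over $\cM$ has no automorphisms other than these, we identify it
with its coarse space. This is harmless, since a multiple of any line
bundle descends, together with its sections.

We write $O(1/k)$ for a sequence in $\Pic(\cM)_{\QQ}$ which lies in a
fixed finite dimensional subspace and has norm at most a constant times
$1/k$.

\begin{lemma}
\label{lemma:KM}
We have $h(k)^{-1}\det\pi_*(kL)=-\Lambda/2+O(1/k)$.
\end{lemma}
\proof The class $\det R\pi_*(kL)$ is a polynomial in $k$ whose term of
degree $n+1$ vanishes. Let $D$ be the coefficient of $k^n$. The
coefficient of $k^n$ in $\det R\pi_*(K-kL)$ is $(-1)^n(D+V\Lambda/n!)$,
and by Serre duality it equals $(-1)^{n+1}D$. Hence
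$D=-V\Lambda/(2\,n!)$. Finally, $h(k)=Vk^n/n!+O(k^{n-1})$. \qed

\subsection{Parameter spaces}
\label{ss:parameter}
Fix $j>0$ such that $N=K+jL$ is very ample for all members of $\cM$.
Let $\cV_1=\pi_*N$, let $r_1$ be its rank, and let $p=r_1+1$.
Projective bundles will parameterize lines. Let
$$B_1\subset\PP(\cV_1^{\oplus p})$$
be the open set of $p$-tuples which span $H^0(X,N)$, and denote the
hyperplane bundle by $\zeta_1$. The complement of $B_1$ has codimension
two in every fiber. A point of $B_1$ gives an embedding
$X\subset\PP^{p-1}$, and the resulting map from $B_1$ to the Hilbert
scheme is quasifinite and separated. Indeed, $N$ determines $L$ up to
finitely many choices, and the relative Picard scheme is separated. So
$B_1$ is a quasiprojective scheme, and the pullback of the Pl\"ucker
bundle of a large degree $l$ is ample. Fix such an $l$ and put
$\cV_2=\pi_*(lN)$.

Let $k=jr$, where $r$ is a large integer to be chosen, and let
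$\cV_0=\pi_*(kL)$. For $i=0,1,2$ let $r_i$ be the rank of $\cV_i$ and
define
$$\delta_i=r_i^{-1}\det\cV_i\in\Pic(\cM)_{\QQ}.$$
Note that $\delta_1$ and $\delta_2$ do not depend on $k$. The universal
embedding over $B_1$ is given by $N+\zeta_1$, so our choice of $l$
means that
\begin{equation}
\label{eq:plucker}
\delta_2+l\zeta_1\quad\text{is ample on }B_1.
\end{equation}

Let $P$ be the space of members of $\cM$ endowed with a basis, up to a
scalar, of each of the three spaces $\cV_i$. By the same argument $P$
is a quasiprojective scheme, and it has an ample line bundle linearized
for $G=\prod_i\PGL(r_i)$. The stacks $[P/G]$ and $[H/G_0]$ coincide
over our component.

\subsection{Covariants and their maximal weights}
\label{ss:covariants}
Fix a point $x\in P$, representing $(X,L)$. A {\bf covariant} of class
$\theta\in\Pic(\cM)_{\QQ}$ is a finite dimensional $G$-module
$R\subset H^0(P,m\theta)$, for some rational $m>0$, whose elements do
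not all vanish at $x$. Evaluation at $x$ gives a nonzero vector
$v\in R^*$, well defined up to a scalar.

A one parameter subgroup $\chi$ of $G$ is given by a basis $(e_{ia})_a$
of each fiber $\cV_{i,x}$ and by rational weights $\chi_{ia}$ with
$\sum_a\chi_{ia}=0$. It multiplies $e_{ia}$ by $t^{-\chi_{ia}}$. We
define the {\bf maximal weight}
$$\lambda_R(\chi)=\frac1m\,\big(\text{order of the pole of }
\chi(t)\cdot v\text{ at }t=0\big).$$
Up to normalization this is the maximal weight of \cite{M} for the
action on $\PP(R^*)$. It is positively homogeneous, so it makes sense
for all rational weights, and in estimating it we may assume that the
weights are integers. The limit of $\chi(t)\cdot v$ as $t\to0$ exists
if and only if $\lambda_R(\chi)\leq0$.

By multiplying sections and rescaling $m$ we can form linear
combinations of covariants with positive rational coefficients. Both
the class and the maximal weight are linear under this operation.

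Our covariants will come from polynomial maps $\phi$, defined over
$\cM$, from a sum of copies of the $\cV_i$ and their duals to a line
bundle $\Theta$. Suppose that $\phi$ is nonzero over $x$ and
homogeneous of degree $d_i$ in $\cV_i$, the variables in $\cV_i^*$
being counted negatively. The coefficients of a suitable power of
$\phi$ in the universal bases then span a covariant of class
$\Theta-\sum d_i\delta_i$. Give the coordinate along $e_{ia}$ the
weight $\chi_{ia}$, and the coordinate along $e_{ia}^*$ the weight
$-\chi_{ia}$. Then the maximal weight is the largest weight of a
monomial occurring in $\phi_x$. The same applies to a finite collection
of maps with equal degrees and target.

\subsection{Potentials and uniform K-stability}
\label{ss:potentials}
We recall some notions from \cite{BHJ,BJ1,BJ2}. A {\bf potential} of
$(X,L)$ is a function on the space of valuations of $X$ of the form
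$$\varphi=\frac1m\max_a\,(\log|s_a|+c_a),$$
where $c_a\in\QQ$, the sections $s_a\in H^0(X,mL)$ have no common zero,
and $\log|s|(\nu)=-\nu(s)$. A {\bf model} is a smooth projective
$\CC^*$-equivariant modification $\cY\to X\times\PP^1$ which is an
isomorphism away from $t=0$, and whose fiber $\cY_0$ has simple normal
crossing support. We put
$K^{\log}_{\cY}=K_{\cY/\PP^1}+\cY_{0,{\rm red}}-\cY_0$.

A potential $\varphi$ corresponds to a relatively semiample $\QQ$-line
bundle $\cL_\varphi$ on some model, which differs from $L$ by a divisor
over $t=0$. If the $c_a$ are integers, $m\cL_\varphi$ is generated over
$\CC$ by the sections $t^{-c_a}s_a$. The Monge--Amp\`ere measure
$\MA(\varphi)$ is the finitely supported probability measure such that
$\int f\MA(\varphi)=D\cdot\cL_\varphi^n/V$ whenever $f$ is the function
corresponding to a divisor $D$ over $t=0$. The measure $\MA(0)$ is the
Dirac mass at the trivial valuation, where every potential attains its
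maximum. One defines
\begin{gather*}
\bE(\varphi)=\frac{\cL_\varphi^{n+1}}{(n+1)V},\qquad
\bJ(\varphi)=\sup\varphi-\bE(\varphi),\\
\bI(\varphi,\psi)=\int(\psi-\varphi)(\MA(\varphi)-\MA(\psi)),\\
\bM_{\cY}(\varphi)=\frac{K^{\log}_{\cY}\cdot\cL_\varphi^n}{V}
+\bar S\,\bE(\varphi),\qquad
\bM(\varphi)=\sup_{\cY}\bM_{\cY}(\varphi).
\end{gather*}
The functional $\bM$ is the non-Archimedean K-energy. The supremum is
attained at any model on which $\cL_\varphi$ is defined.

Suppose that $\sup\varphi=0$, and let $D$ be a line bundle on $X$ such
that $cL\pm D$ are nef. Expanding the intersection numbers gives
\begin{equation}
\label{eq:elementary}
\int(-\varphi)\MA(\varphi)\leq(n+1)\bJ(\varphi),\qquad
|D\cdot\cL_\varphi^n|\leq c(n+1)V\bJ(\varphi).
\end{equation}
Consequently, if $A_X\geq0$ denotes the log discrepancy, any potential
satisfies
\begin{equation}
\label{eq:entropy}
\bM(\varphi)\geq\int A_X\MA(\varphi)-C\,\bJ(\varphi),
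\end{equation}
where $C$ is uniform in bounded families. By \cite{BJ1}, $\bI$
satisfies the triangle inequality up to a factor depending only on $n$,
and there are $C_n$ and $\alpha\in(0,1/2]$, depending only on $n$, such
that
\begin{multline}
\label{eq:holder}
\Big|\int(\varphi_1-\varphi_2)(\MA(\varphi_3)-\MA(\varphi_4))\Big|\\
\leq C_n\,\bI(\varphi_1,\varphi_2)^{\alpha}\,
\bI(\varphi_3,\varphi_4)^{\alpha}\max_i\bJ(\varphi_i)^{1-2\alpha}.
\end{multline}
Completing the set of potentials with $\sup\varphi=0$ with respect to
$\bI$ one obtains the normalized potentials of finite energy. The
functionals $\bJ$ and $\bM_{\cY}$ extend continuously to them, and
$\bM$ is extended by the same supremum.

Let $\Gamma$ be the identity component of $\Aut(X,L)/\CC^*$. Suppose
that it is reductive, and let $T$ be the identity component of its
center. A $\Gamma$-invariant potential $\varphi$ can be written using
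eigenvectors $s_a$ of $T$. Adding to $c_a$ the weight on $s_a$ of a
rational cocharacter $\xi$ of $T$ defines the twist $\varphi_\xi$.
Twisting preserves the order, changes $\bE$ by a constant independent
of $\varphi$, and extends continuously to finite energy. It changes
$\bM$ by the Futaki invariant of $\xi$, which is, up to sign, the
weight of $\xi$ on the fiber of $\Lambda$. Let
$\bJ_T(\varphi)=\inf_\xi\bJ(\varphi_\xi)$. See \cite{H,Li} for these
notions. If $(X,L)$ is cscK then, by the theorems of
Matsushima--Lichnerowicz and Futaki, $\Gamma$ is reductive and acts
trivially on the fiber of $\Lambda$.

\begin{theorem}
\label{thm:YTD}
If $\Gamma$ is reductive then the following are equivalent.
\begin{enumerate}
\item $(X,L)$ is cscK.
\item There is some $\sigma>0$ such that $\bM\geq\sigma\bJ_T$ on all
$\Gamma$-invariant potentials.
\item There is some $\sigma>0$ such that $\bM\geq\sigma\bJ_T$ on all
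finite energy limits of $\Gamma$-invariant potentials.
\end{enumerate}
\end{theorem}

The implication (1)$\Rightarrow$(2) is due to Hisamoto \cite{H},
building on work of Berman, Darvas and Lu. The implication
(3)$\Rightarrow$(1) is due to Li \cite{Li}, building on work of Chen
and Cheng. Boucksom and Jonsson \cite{BJ3} proved (1)$\Rightarrow$(3),
and Trusiani \cite{T} proved that (2) implies the other two.

\section{Four covariants and their maximal weights}
\label{s:covariants}

In this section $x$ represents a cscK manifold $(X,L)$, and $k=jr$ is
large. The letter $C$ denotes constants which may depend on $(X,L)$,
$j$ and $l$, but {\it not on $k$ or $\chi$}. Given $\chi$, we put
$$\varphi=\frac1k\max_a\,(\log|e_{0a}|+\chi_{0a}),$$
$$u_0=\frac1k\max_a\chi_{0a}=\sup\varphi,\qquad
u_1=-\min_a\chi_{1a},\qquad u_2=\max_a\chi_{2a}.$$
Since the weights add up to zero we have $u_i\geq0$, and for fixed $k$
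the sum $|\chi|=u_0+u_1+u_2$ is comparable to a norm of $\chi$.

\subsection{The discriminant}
We begin with a bound on the Chow weight. The argument is that of
\cite{D2}.

\begin{lemma}
\label{lemma:chow}
We have $\bE(\varphi)\geq-Ck^{-2}u_0$. In particular
$\bJ(\varphi)\leq2u_0$.
\end{lemma}
\proof Choose a Hermitian metric on $L$ whose curvature $\omega$ has
constant scalar curvature, and consider the $L^2$ product on
$H^0(X,kL)$ for the measure $\omega^n/V$. The potential $\varphi$ only
depends on the filtration by the spans of
$\{e_{0a}\mid\chi_{0a}\geq c\}$, so we may assume that the $e_{0a}$ are
orthonormal. Since the scalar curvature is constant, the expansion of
the Bergman kernel (see \cite{D1}) gives
$\rho_k:=\sum|e_{0a}|^2=r_0(1+O(k^{-2}))$ in the $C^2$ norm.

Let $f(s)$ be the Monge--Amp\`ere energy of the Kaehler potential
$k^{-1}\log\sum e^{s\chi_{0a}}|e_{0a}|^2$. The function $f$ is convex
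and its slope at infinity is $\bE(\varphi)$ (see \cite{Z,D2}). Hence
$$\bE(\varphi)\geq f'(0)=\frac1k\sum_a\chi_{0a}
\int_X\frac{|e_{0a}|^2}{\rho_k}\,
\frac{(\omega+k^{-1}dd^c\log\rho_k)^n}{V}.$$
Each integral is $r_0^{-1}(1+O(k^{-2}))$, uniformly in the choice of
basis. The lemma follows from $\sum\chi_{0a}=0$ and
$\sum|\chi_{0a}|\leq2r_0ku_0$. \qed

To estimate the weights of resultants we use the following observation,
which goes back to Mumford. Let $\cL_0,\dots,\cL_n$ be line bundles on
a model $\cX$ which differ from line bundles $L_i$ on $X$ by divisors
over $t=0$. Let $s_i$ be sections of $\cL_i$ over $\CC$ with no common
zero on $\cX_0$. Their resultant generates $\la\cL_0,\dots,\cL_n\ra$ at
$t=0$, and this line bundle is trivialized over $\PP^1\setminus\{0\}$.
So, as a function of $t$ with values in $\la L_0,\dots,L_n\ra$,
\begin{equation}
\label{eq:pole}
\la s_0,\dots,s_n\ra\text{ has a pole of order }
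\cL_0\cdots\cL_n\text{ at }t=0.
\end{equation}

Let $\sigma>0$ be as in (2) of Theorem \ref{thm:YTD}.

\begin{lemma}
\label{lemma:dis}
There is a covariant $R_1$ of class
$(1+\frac12(n+1)^2)\Lambda+O(1/k)$ such that, if $\chi$ commutes with
$\Gamma$,
$$\lambda_{R_1}(\chi)\geq\frac{\sigma}{2}u_0
-\sigma\big(\bJ(\varphi)-\bJ_T(\varphi)\big).$$
\end{lemma}
\proof The determinant of the $1$-jets of $n+1$ sections of $kL$ is a
section $\Jac(s_0,\dots,s_n)$ of $K+(n+1)kL$. Consider the polynomial
map
$$\phi(s_0,\dots,s_n)=\la\Jac(s_0,\dots,s_n),s_1,\dots,s_n\ra$$
on $\cV_0^{\oplus(n+1)}$. Its target is $k^nV\Lambda$, and its degree
is
$$(n+1)k^nV+n\,(K+(n+1)kL)\cdot(kL)^{n-1}=c_kk^nV,$$
where $c_k=(n+1)^2-\bar S/k$. We will see in a moment that
$\phi_x\neq0$. Dividing by $k^nV$ we get a covariant $R_1$ of class
$\Lambda-c_k\delta_0$. By Lemma \ref{lemma:KM} this class has the
required form.

Take a model $\cX$ on which $\cH=k\cL_\varphi$ is a line bundle,
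generated over $\CC$ by the sections $t^{-\chi_{0a}}e_{0a}$. Let
$s_0,\dots,s_n$ be general linear combinations of these. Then
$\Jac(s_0,\dots,s_n)$ is a regular section of
$K^{\log}_{\cX}+(n+1)\cH$ over $\CC$. By Bertini's theorem,
$s_1,\dots,s_n$ cut out on $\cX_{0,{\rm red}}$ a finite reduced set of
smooth points, at which $s_0\neq0$. At such a point the functions
$y_i=s_i/s_0$ and an equation of $\cX_{0,{\rm red}}$ are local
coordinates. So $dy_1\wedge\dots\wedge dy_n\wedge dt/t$ generates
$K_{\cX}+\cX_{0,{\rm red}}$ there, which means that
$\Jac(s_0,\dots,s_n)=s_0^{n+1}dy_1\wedge\dots\wedge dy_n$ does not
vanish there. Thus $\phi_x\neq0$, and (\ref{eq:pole}) gives
$$\lambda_{R_1}(\chi)\geq
\frac{(K^{\log}_{\cX}+(n+1)\cH)\cdot\cH^n}{k^nV}
=\bM(\varphi)+c_kk\,\bE(\varphi).$$
If $\chi$ commutes with $\Gamma$ then $\varphi$ is $\Gamma$-invariant,
so $\bM(\varphi)\geq\sigma\bJ_T(\varphi)$. Since
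$\bJ(\varphi)=u_0-\bE(\varphi)$, we obtain
$$\lambda_{R_1}(\chi)\geq\sigma u_0+(c_kk-\sigma)\bE(\varphi)
-\sigma\big(\bJ(\varphi)-\bJ_T(\varphi)\big).$$
By Lemma \ref{lemma:chow} the middle term is at least $-Cu_0/k$. \qed

\subsection{The mixed resultant}

\begin{lemma}
\label{lemma:res}
There is a covariant $R_2$ of class $l\Lambda-\delta_2+O(1/k)$ such
that $\lambda_{R_2}(\chi)\geq\frac12u_2-Cu_0$ for all $\chi$.
\end{lemma}
\proof Consider the resultant on $\cV_2\oplus\cV_0^{\oplus n}$. Its
target is $\la lN,kL,\dots,kL\ra=lk^nV\Lambda$. It has degree $k^nV$ in
$\cV_2$ and degree $nlk^{n-1}N\cdot L^{n-1}$ in $\cV_0$. Dividing by
$k^nV$ we get a covariant $R_2$ of the stated class.

Let $\psi=\max_a(\log|e_{2a}|+\chi_{2a})$. Apply (\ref{eq:pole}) to one
general combination of the $t^{-\chi_{2a}}e_{2a}$ and $n$ general
combinations of the $t^{-\chi_{0a}}e_{0a}$. This gives
$$\lambda_{R_2}(\chi)\geq\int\psi\MA(\varphi)
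+\frac lV\,N\cdot\cL_\varphi^n.$$
The last term does not increase if we replace $\varphi$ by
$\varphi-u_0$, so by (\ref{eq:elementary}) it is at least
$-C\bJ(\varphi)$. Fix $c$ such that $cL-lN$ is very ample. Then
$\psi/c$ is a potential of $(X,L)$. We have $\sup\psi=u_2$ and
$\psi\geq-r_2u_2$, so $\bJ(\psi/c)\leq Cu_2$. Applying
(\ref{eq:holder}) to $(\psi/c,0,\varphi,0)$ we get
$$\Big|\int\psi\MA(\varphi)-u_2\Big|\leq
C\,\bJ(\varphi)^{\alpha}\max\{\bJ(\varphi),u_2\}^{1-\alpha}
\leq\frac12u_2+C\,\bJ(\varphi).$$
Finally, $\bJ(\varphi)\leq2u_0$ by Lemma \ref{lemma:chow}. \qed

\subsection{The Pl\"ucker bundle}
We will twice use the following form of Hartogs' theorem. Suppose that
an open subset of a product of projective bundles over $\cM$ has a
complement of codimension at least two in every fiber. Then the
structure sheaf has depth at least two along the complement, however
singular $\cM$ may be. So the sections, over the open subset, of any
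line bundle defined on the whole product extend. For the line bundles
below, the extensions are polynomial maps.

By (\ref{eq:plucker}) we can fix a rational number $\tau\in(0,l)$ such
that
$$\delta_2-\tau\delta_1+(l-\tau)\zeta_1+\theta$$
is ample on $B_1$ for $\theta=0$. We call $\theta\in\Pic(\cM)_{\QQ}$
{\bf admissible} if this class is ample. The notion does not depend on
$k$, and the admissible classes meet every finite dimensional subspace
in an open set.

\begin{lemma}
\label{lemma:amp}
For any admissible $\theta$ there is a covariant $R_3$ of class
$\delta_2-l\delta_1+\theta$ such that
$\lambda_{R_3}(\chi)\geq-(l-\tau)u_1$ for all $\chi$.
\end{lemma}
\proof Some multiple $m$ of the ample class has a section which is not
identically zero over $x$. It is a polynomial map of degree $m(l-\tau)$
on $\cV_1^{\oplus p}$, with target $m(\delta_2-\tau\delta_1+\theta)$.
All its variables have weight at least $-u_1$. Now divide by $m$. \qed

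\subsection{Weak positivity}
The last covariant has to make up for the loss in Lemma
\ref{lemma:amp}. It comes from the following theorem of Viehweg
\cite[Chapter 6]{V}, in which the base may have arbitrary
singularities.

\begin{theorem}
\label{thm:viehweg}
Let $f:Y\to B$ be a flat projective Gorenstein morphism of reduced
quasiprojective schemes, whose fibers are normal varieties with
rational singularities. Then $f_*\omega_{Y/B}$ is locally free and
weakly positive over $B$. In particular, for any ample $\QQ$-line
bundle $A$ on $B$, the class $\cO(1)+A$ is semiample on
$\PP((f_*\omega_{Y/B})^*)$.
\end{theorem}

Recall that $k=jr$. Let us say that a nonzero $s\in H^0(X,kL)$ is
{\bf mild} if the pair $(X,\frac1r\ddiv s)$ is klt. This is an open
condition in families, and it holds if $s$ has multiplicity less than
$r$ at every point (see \cite[Section 9.5]{L}). Let
$$B\subset B_1\times_{\cM}\PP(\cV_0)$$
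be the open set where the section in $\cV_0$ is mild. For large $k$ the
bundle $kL$ separates $2$-jets on all members of $\cM$, so the sections
with a point of multiplicity at least $3$ have codimension at least
$\binom{n+2}{2}-n\geq2$. Hence the complement of $B$ in
$\PP(\cV_1^{\oplus p})\times_{\cM}\PP(\cV_0)$ has codimension at least
two in every fiber. Let $\zeta_0$ and $\zeta^*$ be the hyperplane
bundles of $\PP(\cV_0)$ and $\PP(\cV_1^*)$.

\begin{lemma}
\label{lemma:semiample}
For any ample $\QQ$-line bundle $A$ on $B$, the class
$\zeta^*+\frac1r\zeta_0+A$ is semiample on $B\times_{\cM}\PP(\cV_1^*)$.
\end{lemma}
\proof The scalars act trivially on $jL+\zeta_1$ and on
$\zeta_0-r\zeta_1$, so these are honest line bundles on the universal
family and on $B$. By the Bloch--Gieseker construction there is a
finite flat surjection $B'\to B$, with $B'$ reduced, on which
$\zeta_0-r\zeta_1$ has an $r$-th root. Semiampleness descends along
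such maps by taking norms, so we may work over $B'$. On the family
$\cX\to B'$ we then have a line bundle $F=jL+\frac1r\zeta_0$ and a
tautological section $s$ of $rF$.

Let $Y\subset\PP(\cO\oplus F^{\oplus(r-1)})$ be the hypersurface
$$s\,y_0^r=y_1^r+\dots+y_{r-1}^r,$$
and let $f:Y\to B'$ be the projection. It is flat and Gorenstein with
connected fibers. By adjunction $\omega_{Y/B'}$ is the pullback of
$K+F$. Since $r\geq3$, the direct image of $\cO_Y$ on $\cX$ is
$\cO_{\cX}$. So $f_*\omega_{Y/B'}$ is $\cV_1$ twisted by
$\frac1r\zeta_0$.

A fiber of $f$ can only be singular where $y_1=\dots=y_{r-1}=0$, and
there it has the equation $s-\sum y_i^r=0$. The minimal exponent of
$\sum y_i^r$ is $(r-1)/r$. That of $s$ is at least its log canonical
threshold, which exceeds $1/r$ because $s$ is mild. By the
Thom--Sebastiani theorem \cite{S2}, the minimal exponent of the
equation is the sum of the two, so it exceeds $1$. By \cite{S1} the
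fiber has rational singularities. Now apply Theorem \ref{thm:viehweg}.
\qed

\begin{lemma}
\label{lemma:mild}
For any $\chi$ there is a mild section in the span of the vectors
$e_{0a}$ with $\chi_{0a}\geq-Cku_0$.
\end{lemma}
\proof Fix $c\in(0,1/j)$ such that $kL$ separates
$\lfloor ck\rfloor$-jets at every point of $X$ for large $k$. The
sections vanishing to order greater than $\lfloor ck\rfloor$ at a given
point form a subspace of codimension at least $(ck)^n/n!$. This is
bigger than $\eta r_0$ for some $\eta>0$ independent of $k$.

The numbers $ku_0-\chi_{0a}$ are nonnegative with mean $ku_0$, so at
most $\eta r_0$ of them exceed $ku_0/\eta$. Hence the span $W$ of the
$e_{0a}$ with $\chi_{0a}\geq-ku_0/\eta$ has codimension at most
$\eta r_0$. Therefore its base ideal $\mathfrak b$ has order at most
$ck<r$ at every point, and the multiplier ideal
$\cJ(\mathfrak b^{1/r})$ is trivial. For general $s\in W$ this ideal
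equals $\cJ(\frac1r\ddiv s)$, by \cite[Proposition 9.2.26]{L}. \qed

\begin{lemma}
\label{lemma:pos}
There are $\gamma\in\Pic(\cM)_{\QQ}$ and $a>0$, depending on $k$, with
the following property. For any rational $\epsilon\in(0,1/r]$ there is
a covariant $R_4$ of class $\delta_1-\frac1r\delta_0+\epsilon\gamma$
such that
$$\lambda_{R_4}(\chi)\geq(1-\epsilon al)u_1-Cu_0$$
for all $\chi$. The constant $C$ does not depend on $\epsilon$.
\end{lemma}
\proof By (\ref{eq:plucker}), $A=\zeta_0+a(\delta_2+l\zeta_1)$ is ample
on $B$ for a large integer $a$. By Lemma \ref{lemma:semiample}, some
multiple $m$ of $\zeta^*+\frac1r\zeta_0+\epsilon A$ is generated by
finitely many sections. These extend to polynomial maps on
$\cV_1^*\oplus\cV_0\oplus\cV_1^{\oplus p}$ with target
$m\epsilon a\delta_2$. Their degrees in the three summands are $m$,
$m(\frac1r+\epsilon)$ and $m\epsilon al$. Dividing by $m$ we get a
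covariant of the stated class, with
$\gamma=a(\delta_2-l\delta_1)-\delta_0$.

Let $e^*$ be a vector of the dual basis of $\cV_{1,x}^*$ with weight
$u_1$, let $s$ be the section given by Lemma \ref{lemma:mild}, and let
$w$ be any $p$-tuple spanning $\cV_{1,x}$. One of our polynomials does
not vanish at $(e^*,s,w)$, so one of its monomials does not vanish
there. The weight of this monomial, divided by $m$, is at least
$$u_1-\Big(\frac1r+\epsilon\Big)Cku_0-\epsilon al\,u_1.$$
Since $(\frac1r+\epsilon)k\leq2j$, the lemma follows. \qed

\section{Proof of Theorem \ref{thm:section}}
\label{s:proof-section}

We use the same letters $x$ and $Z$ for a point of $P$ representing the
given cscK manifold and for the closed invariant subset of $P$
corresponding to $Z$.

\subsection{A covariant whose class is a multiple of $\Lambda$}
Let $C$ be a constant which works in Lemmata \ref{lemma:res} and
\ref{lemma:pos}. We make three choices, in this order.

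First we fix an integer $b$ such that $b\sigma/2\geq(l+1)C+1$. By
Lemmata \ref{lemma:KM}, \ref{lemma:dis}, \ref{lemma:res},
\ref{lemma:amp} and \ref{lemma:pos}, the class of $bR_1+R_2+R_3+lR_4$
is
$$e\Lambda+\theta+\theta_k+\epsilon l\gamma,\qquad
e=b\big(1+\tfrac12(n+1)^2\big)+l>0,$$
where $\theta_k=O(1/k)$ depends neither on $\theta$ nor on $\epsilon$.
Note that $\delta_1$ and $\delta_2$ have cancelled.

Next we fix $k$ so large that the results of Section
\ref{s:covariants} hold and $-\theta_k$ is admissible. Let $R_0$ be a
covariant, of some class $\beta$, which defines an immersion of $P$
into a projective space. Since $R_0$ has finitely many weights, we have
$\lambda_{R_0}(\chi)\geq-C'|\chi|$ for some $C'$.

Finally we take $\epsilon>0$ small and rational, so that
$\theta=-\theta_k-\epsilon(l\gamma+\beta)$ is admissible. With this
$\theta$, the covariant
$$R=bR_1+R_2+R_3+lR_4+\epsilon R_0$$
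has class exactly $e\Lambda$. If $\chi$ commutes with $\Gamma$, adding
our estimates gives
$$\lambda_R(\chi)\geq u_0+(\tau-\epsilon al^2)u_1+\tfrac12u_2
-\epsilon C'|\chi|-b\sigma\big(\bJ(\varphi)-\bJ_T(\varphi)\big).$$
So if $\epsilon$ is small enough there is some $c>0$ such that, for all
these $\chi$,
\begin{equation}
\label{eq:key}
\lambda_R(\chi)\geq c\,|\chi|
-b\sigma\big(\bJ(\varphi)-\bJ_T(\varphi)\big).
\end{equation}

\subsection{The orbit is closed}
Let $v\in R^*$ be the evaluation at $x$. The group $\Gamma\subset G$
fixes $x$ and acts trivially on the fiber of $\Lambda$, so it fixes
$v$. This is where we need the class of $R$ to be exactly proportional
to $\Lambda$.

\begin{lemma}
The orbit $G\cdot v$ is closed in $R^*$.
\end{lemma}
\proof Suppose it is not. Since $\Gamma$ is reductive, by
\cite[Corollary 4.5]{Ke} there is a one parameter subgroup $\chi$
commuting with $\Gamma$ such that $\lim_{t\to0}\chi(t)\cdot v$ exists
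and lies outside $G\cdot v$. For any rational cocharacter $\xi$ of $T$
we have $\lambda_R(\chi+\xi)=\lambda_R(\chi)\leq0$, because $T$ fixes
$v$. The potential attached to $\chi+\xi$ is $\varphi_\xi$, up to an
additive constant. So (\ref{eq:key}) gives
$$c\,|\chi+\xi|\leq b\sigma\big(\bJ(\varphi_\xi)-\bJ_T(\varphi)\big).$$
The infimum over $\xi$ of the right hand side is zero. Hence $\chi$
lies in the real span of the cocharacters of $T$, so it is a one
parameter subgroup of $T$. But then it fixes $v$, a contradiction. \qed

Let $P^\circ\subset P$ be the complement of the base locus of $R$.
Thanks to the factor $R_0$, the map $P^\circ\to\PP(R^*)$ is an
immersion. Let $\overline P$ be the closure of its image. The set
$(\overline P\setminus P^\circ)\cup(Z\cap P^\circ)$ is closed and
invariant and does not contain $x$. So the affine cone over it,
including the origin, is disjoint from the closed orbit $G\cdot v$.
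Invariants separate disjoint closed invariant sets. Hence there is a
homogeneous invariant polynomial of positive degree which vanishes on
this cone and not at $v$. It defines an invariant section $s$ of a
multiple of $\Lambda$ on $P$, which vanishes on the base locus of $R$.
Therefore $P_s=\overline P_s$ is affine, contains $x$, and is disjoint
from $Z$.

\subsection{From $P$ to $H$}
\label{ss:nonreduced}
Being invariant, $s$ is a section over the stack $[P/G]$. Extending it
by zero to the other components we get an invariant section over
$H_{\rm red}$. The fiber product of $P_s$ and $(H_{\rm red})_s$ over
the stack is a principal $G_0$-bundle over $P_s$, hence affine. It is
also a principal $G$-bundle over $(H_{\rm red})_s$, and $G$ is
reductive. So $(H_{\rm red})_s$ is affine, and so are its nilpotent
thickenings.

It remains to lift a power of $s$ to $H$. It suffices to do this
through one thickening $H'\subset H''$ defined by an ideal $I$ of
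square zero. If $s$ is a section of $m\Lambda$ on $H'$, the obstruction
is a class $o(s)\in H^1(H',I\otimes m\Lambda)$, and
$o(s^i)=i\,s^{i-1}o(s)$. Under multiplication by $s$ we have
$$\varinjlim_i H^1(H',I\otimes im\Lambda)=H^1(H'_s,I)=0.$$
So $s^i$ lifts for large $i$, and the Reynolds operator makes the lift
invariant. This proves Theorem \ref{thm:section}.

\section{Proof of Theorem \ref{thm:main}}
\label{s:proof-main}

\subsection{Mumford's quotient}
Let $U\subset H$ be the union of the affine sets of the form $H_s$,
where $s$ is an invariant section of a positive multiple of $\Lambda$.
By \cite[Theorem 1.10]{MFK} there is a good quotient $q:U\to Q$, the
scheme $Q$ is quasiprojective, and a multiple of $\Lambda$ descends to
an ample line bundle on $Q$. Each of these sets $H_s$ is a union of
fibers of $q$. Each fiber contains exactly one closed orbit, which lies
in the closure of all its other orbits.

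Let $x\in H^{ps}$. Theorem \ref{thm:section}, applied with
$Z=\overline{G_0\cdot x}\setminus G_0\cdot x$, shows that $x\in U$ and
that its orbit is closed in $U$. Since $U$ is open and invariant, it
follows that
\begin{equation}
\label{eq:saturated}
H^{ss}=q^{-1}(q(H^{ps})).
\end{equation}

\subsection{Proof of (1)}
We use the following result of Sz\'ekelyhidi \cite[proof of Theorem
2]{Sz} and Br\"onnle \cite{B}.

\begin{theorem}
\label{thm:deformation}
Any sufficiently small deformation of a polarized cscK manifold admits
a (possibly trivial) test configuration whose central fiber is smooth
and cscK.
\end{theorem}

The total space of such a test configuration is smooth, so the line
bundle $L$ itself extends over it. Thus every polystable point has a
neighborhood, in the classical topology, consisting of semistable
points. The orbit of any semistable point meets one of these
neighborhoods, so $H^{ss}$ is open in the classical topology. To pass
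to the Zariski topology we need the next lemma, which is proved in
Section \ref{s:generic}.

\begin{lemma}
\label{lemma:generic}
Consider a family of polarized manifolds over an irreducible variety
$S$. If the fibers over a nonempty classically open subset of $S$ are
cscK, then so are the fibers over a nonempty Zariski open subset.
\end{lemma}

The set of points whose orbit is closed in $U$ is constructible, since
these are the orbits of minimal dimension in their fiber. It contains
$H^{ps}$. Let $S$ be an irreducible locally closed subset of it, and
suppose that $S$ contains a polystable point. The nearby points of $S$
are semistable and have closed orbit in $U$, so they are polystable. By
Lemma \ref{lemma:generic} (applied after an \'etale base change, over
which $L$ is defined), $H^{ps}$ contains a nonempty Zariski open subset
of $S$. By Noetherian induction $H^{ps}$ is constructible. By
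(\ref{eq:saturated}) and Chevalley's theorem so is $H^{ss}$. A
constructible set which is classically open is Zariski open, and (1)
follows.

\subsection{Proofs of (2), (3) and (4)}
By (1) and (\ref{eq:saturated}), $H^{ss}$ is an open union of fibers of
$q$. So $M=q(H^{ss})$ is open in $Q$ and $H^{ss}\to M$ is a good
quotient. Its closed orbits are the polystable ones, and the ample line
bundle on $Q$ restricts to an ample line bundle on $M$. This proves (2)
and (3).

For (4), apply Theorem \ref{thm:section} with $Z=H\setminus H^{ss}$.
The resulting invariant open sets cover $H^{ps}$, hence $H^{ss}$. Take
a finite subcover by affine sets $H_{s_i}$. Any regular function on
$H_{s_i}$, multiplied by a high power of $s_i$, extends to a section
over $H$ vanishing outside $H_{s_i}$. So, replacing the $s_i$ by
powers, we find a finite dimensional $G_0$-module
$R\subset H^0(H,m\Lambda)$ which contains the $s_i$, whose elements
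vanish outside $H^{ss}$, and such that $R/s_i$ generates the ring of
functions of $H_{s_i}$. Evaluation at $x$ is nonzero exactly when
$x\in H^{ss}$, and it identifies $H_{s_i}$ equivariantly with a closed
subscheme of the hyperplane $\{s_i=1\}\subset R^*$. Now (4) follows
from (2).

\section{Generic limits of destabilizing potentials}
\label{s:generic}

Here we prove Lemma \ref{lemma:generic}. We approximate destabilizing
potentials on special fibers by multiplier ideals, as in \cite{BBJ},
and pass to a limit on the generic fiber. Limits of this kind were
introduced by de Fernex and Musta\c t\u a \cite{FM}. For Fano
varieties, uniform approximation by multiplier ideals was used to prove
openness by Blum and Liu \cite{BL}.

\subsection{The generic fiber}
Suppose that the points of $S$ with non cscK fiber are Zariski dense.
The family is defined over a countable algebraically closed field
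$F\subset\CC$. Enumerate the proper closed $F$-subvarieties of $S$, and
choose $z_i\in S$ outside the first $i$ of them so that the fiber
$(X_i,L_i)$ is not cscK. Fix a nonprincipal ultrafilter on the indices;
``almost all $i$'' refers to it. The ultrapower $\KK$ of $\CC$ is an
algebraically closed field with the cardinality of the continuum, and
$z=(z_i)\in S(\KK)$ is generic over $F$. Let $(X,L)$ be the fiber over
$z$.

Any finite collection of algebraic data over $\KK$ is defined over a
finitely generated $\CC$-subalgebra $D\subset\KK$. Choosing
representatives of its generators gives a sequence of points of
$\Spec D$, almost all of which lie in any given nonempty open subset.
So such data on $X$ specialize to $X_i$ for almost all $i$, and this
preserves constructible properties and intersection numbers.

The given classically open set contains a point $z'$ which is generic
over $F$, and there is an $F$-isomorphism $\KK\simeq\CC$ taking $z$ to
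$z'$. Hence $(X,L)$ has all the algebraic properties of a cscK
manifold: its group $\Gamma$ is reductive, its Futaki invariant
vanishes, and it satisfies (3) of Theorem \ref{thm:YTD}. Being
reductive, $\Gamma$ is the base change of a complex group, which we
also call $\Gamma$. For almost all $i$ this is the connected
automorphism group of $(X_i,L_i)$, and the Futaki invariant of
$(X_i,L_i)$ vanishes. From now on $C$ denotes constants independent of
$i$ and $m$.

By Theorem \ref{thm:YTD} there are $\Gamma$-invariant potentials
$\varphi_i$ on $X_i$ with $\bM(\varphi_i)<\bJ_T(\varphi_i)/i$. Since
$\bM$ is invariant under twisting, (\ref{eq:entropy}) gives
$\bM\geq-C\bJ_T$, so $\bJ_T(\varphi_i)>0$. After twisting, adding a
constant and rescaling the weights, we may assume that
$$\sup\varphi_i=0,\qquad\bJ(\varphi_i)=1,\qquad
\bJ_T(\varphi_i)\geq\tfrac12,\qquad\bM(\varphi_i)\leq1/i.$$
Then (\ref{eq:entropy}) gives $\int A_{X_i}\MA(\varphi_i)\leq C$.

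\subsection{Approximation by bounded data}
Write $\varphi_i=c_i\log|I_i|$, where $I_i$ is a
$\Gamma\times\CC^*$-invariant ideal on $X_i\times\CC$ cosupported on
$t=0$, and $I_i\otimes c_i^{-1}L_i$ is globally generated. Here
$-\log|I_i|(\nu)$ is the value on $I_i$ of the invariant extension of
$\nu$ with $\nu(t)=1$. For $m\geq1$ let $\cJ_{i,m}=\cJ(I_i^{mc_i})$. By
Nadel vanishing and Castelnuovo--Mumford regularity there is an integer
$d\geq1$, independent of $i$ and $m$, such that
$\cJ_{i,m}\otimes(m+d-1)L_i$ is globally generated. So
$$\psi_{i,m}=\frac{1}{m+d}\log|\cJ_{i,m}|$$
is a $\Gamma$-invariant potential. Subadditivity and the definition of
multiplier ideals give
$$m\varphi_i\leq\log|\cJ_{i,m}|\leq m\varphi_i+A_{X_i}+1$$
(see \cite[Section 5]{BBJ}). Hence $\varphi_i\leq\psi_{i,m}\leq0$ and,
using (\ref{eq:elementary}),
\begin{equation}
\label{eq:close}
\int(\psi_{i,m}-\varphi_i)\MA(\varphi_i)\leq
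\frac{1}{m+d}\int(A_{X_i}+1-d\,\varphi_i)\MA(\varphi_i)\leq\frac Cm.
\end{equation}
The left hand side is an upper bound for $\bI(\varphi_i,\psi_{i,m})$
and, by the concavity of $\bE$, for $\bE(\psi_{i,m})-\bE(\varphi_i)$.
Since twisting preserves the order and the differences of energies, we
deduce that
\begin{equation}
\label{eq:cauchy}
\bI(\psi_{i,m},\psi_{i,m'})\leq\frac{C}{\min\{m,m'\}},\qquad
\bJ((\psi_{i,m})_\xi)\geq\frac12-\frac Cm\quad\text{for all }\xi.
\end{equation}

\begin{lemma}
\label{lemma:bounded}
There are integers $e_m$, independent of $i$, such that
$t^{e_m}\in\cJ_{i,m}$.
\end{lemma}
\proof On the normalized blow up of $\cJ_{i,m}$, the line bundle
$(m+d)\cL_{\psi_{i,m}}$ is relatively ample. So the valuation $\nu$
defined by any component of the central fiber has mass at least
$(m+d)^{-n}V^{-1}$ for $\MA(\psi_{i,m})$. Since
$\bJ(\psi_{i,m})\leq1$, (\ref{eq:elementary}) gives
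$-\psi_{i,m}(\nu)\leq(n+1)(m+d)^nV$. Thus, for
$e_m=(n+1)(m+d)^{n+1}V$, the function $t^{e_m}$ lies in the integral
closure of $\cJ_{i,m}$. Multiplier ideals are integrally closed. \qed

By Lemma \ref{lemma:bounded} and $\CC^*$-invariance,
$\cJ_{i,m}\otimes(m+d)L_i$ is generated by spaces $t^eW_{i,e}$ with
$0\leq e\leq e_m$ and $W_{i,e}\subset H^0(X_i,(m+d)L_i)$. For fixed $m$
the sequences $(W_{i,e})_i$ define subspaces of $H^0(X,(m+d)L)$. We
obtain a $\Gamma$-invariant potential $\psi_m$ on $X$, with
$\sup\psi_m=0$, which specializes to $\psi_{i,m}$ for almost all $i$.

\subsection{Proof of Lemma \ref{lemma:generic}}
The inequalities (\ref{eq:cauchy}) pass to the $\psi_m$. So these
converge to a potential $\psi$ of finite energy, and
$\bJ_T(\psi)\geq1/2$. We are going to prove that $\bM(\psi)\leq0$,
which contradicts (3) of Theorem \ref{thm:YTD}.

Let $\cY$ be any model of $X$. Choose a potential $\rho$ and a number
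$c$ such that $\cL_\rho$ is defined on $\cY$ and
$c\cL_\rho\pm K^{\log}_{\cY}$ are relatively ample. Specialize these
data to $\cY_i$ and $\rho_i$. Write $\cL=\cL_{\varphi_i}$ and
$\cL'=\cL_{\psi_{i,m}}$. Then $\cL'-\cL$ is an effective divisor over
$t=0$, and therefore
\begin{align*}
\big|K^{\log}_{\cY_i}\cdot(\cL'^n-\cL^n)\big|
&\leq c\,(\cL'-\cL)\cdot\cL_{\rho_i}\cdot
\sum_{a=0}^{n-1}\cL'^a\cdot\cL^{n-1-a}\\
&\leq3^ncV\int(\psi_{i,m}-\varphi_i)
\MA\Big(\frac{\rho_i+\psi_{i,m}+\varphi_i}{3}\Big).
\end{align*}
Since $\bJ$ is convex, all the potentials here have $\bJ$ bounded
independently of $i$ and $m$. By (\ref{eq:holder}) and (\ref{eq:close})
the last expression is at most $C_{\cY}m^{-\alpha}$, where $C_{\cY}$
does not depend on $i$ or $m$. Hence, enlarging $C_{\cY}$, we have for
almost all $i$
$$\bM_{\cY}(\psi_m)=\bM_{\cY_i}(\psi_{i,m})\leq
\bM_{\cY_i}(\varphi_i)+C_{\cY}m^{-\alpha}\leq
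\frac1i+C_{\cY}m^{-\alpha}.$$
Letting first $i$ and then $m$ go to infinity we get
$\bM_{\cY}(\psi)\leq0$. Since $\cY$ was arbitrary, $\bM(\psi)\leq0$.
This completes the proof of Lemma \ref{lemma:generic}, and with it that
of Theorem \ref{thm:main}.

\end{document}
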